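\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\lk{lk}

\title{Bottom tangles and the $2$--loop polynomial of ribbon knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Alexander polynomial of a ribbon knot has the form $f(t)f(t^{-1})$. We prove a counterpart of this fact for the next term in the loop expansion of the Kontsevich invariant: the $2$--loop polynomial of a ribbon knot lies in the product of the ideal $(f(t_1),f(t_2),f(t_3))$ and its conjugate. There are algebraically slice knots which violate this condition.

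For an Alexander polynomial $\Delta$ such that $\Delta(t)\Delta(t^2)$ has no repeated root, we determine the rational span of the $2$--loop polynomials of all knots and of ribbon knots. In this case our condition is the only linear one special to ribbon knots. We also express the values which it constrains by twisted triple cup products. The proofs use bottom tangles in a solid torus.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Fox and Milnor \cite{FM}, the Alexander polynomial of a ribbon knot factors as $f(t)f(t^{-1})$. One would like to find further restrictions of this kind in the Kontsevich invariant. Finitely many of its coefficients will not do: Ng \cite{Ng} proved that a knot with zero Arf invariant shares any given finite set of rational Vassiliev invariants with some ribbon knot.

The loop expansion (see Rozansky \cite{Ro}, Kricker \cite{Kr} and Garoufalidis--Kricker \cite{GK}) collects infinitely many coefficients in each of its terms. The first term is the Alexander polynomial, and the second is the \emph{$2$--loop polynomial}. Bar-Natan and van der Veen \cite{BV} constructed an invariant $\theta$ which is computable in polynomial time, conjectured that it is the $2$--loop polynomial up to normalization, and expressed the hope that it has something to say about ribbon knots.

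In this paper we answer this question for the $2$--loop polynomial. Our approach resembles the method proposed by Habiro \cite{Ha} for finding the range of a quantum invariant on a class of links: describe the class by bottom tangles, and trace the invariant through the operations which preserve the description. We use
\begin{itemize}
\item bottom tangles in a handlebody \cite[Section 14.4]{Ha}, here of genus one,
\item a description of ribbon knots by bottom tangles in which half of the components are trivial, similar to that of \cite[Section 11.2]{Ha},
\item local moves which preserve this description and change the invariant in a prescribed way.
\end{itemize}

\subsection{The $2$--loop polynomial}
Set $\Lambda=\Z[t^{\pm1}]$ and
\[
R=\Z[\tfrac16][t_1^{\pm1},t_2^{\pm1},t_3^{\pm1}]/(t_1t_2t_3-1).
\]
A bar denotes inversion of all the variables. For a function $p(t)$ we write $p_i=p(t_i)$. Let $\Gamma$ be the group of order $12$ generated by the bar and the permutations of $t_1,t_2,t_3$, and set $\Sym=\sum_{g\in\Gamma}g$.

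Let $K\subset S^3$ be a knot with Alexander polynomial $\Delta$, normalized by $\bar\Delta=\Delta$ and $\Delta(1)=1$. The $2$--loop part of the logarithm of its Kontsevich invariant is a finite sum of theta graphs. The three edges of each graph, oriented from one vertex to the other, carry \emph{beads} $p,q,r\in\Delta^{-1}\Q[t^{\pm1}]$. The $2$--loop polynomial is the corresponding sum
\[
\Theta_K=\Delta_1\Delta_2\Delta_3\sum\Sym(p_1q_2r_3),
\]
see Ohtsuki \cite{Oh}. It is a $\Gamma$--invariant element of $R$. We have $\Theta_K(1,1,1)=0$, since the Kontsevich invariant has no component without legs.

Throughout, $\F$ is a field of characteristic other than $2$ and $3$. A \emph{point} is a triple $(\alpha,\beta,\gamma)\in\F^3$ with $\alpha\beta\gamma=1$.

\subsection{A Fox--Milnor condition}
For $f\in\Lambda$, let $I_f$ denote the ideal $(f_1,f_2,f_3)$ of $R$. The \emph{polynomial} of a ribbon disc is the order $f$ of the Alexander module of its exterior. It satisfies $\Delta=f\bar f$.

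\begin{Theorem}\label{A}
If $K$ bounds a ribbon disc with polynomial $f$, then
\[
\Theta_K\in I_f\,I_{\bar f}.
\]
In particular, over any $\F$, $\Theta_K$ vanishes at each point whose coordinates are roots of $f$.
\end{Theorem}

The next result shows that this is a real restriction.

\begin{Theorem}\label{B}
Let $\Delta\in\Lambda$ satisfy $\bar\Delta=\Delta$ and $\Delta(1)=1$. Let $(\alpha,\beta,\gamma)$ be a point whose coordinates are distinct roots of $\Delta$ in $\F$. Then there is a knot $K$ with Alexander polynomial $\Delta$ such that $\Theta_K(\alpha,\beta,\gamma)\neq0$.
\end{Theorem}

\begin{example}
Let $f$ be $t^3-t-1$ or $3t^3-4t+2$, and set $\Delta=f\bar f$. In both cases $f$ is irreducible and coprime to $\bar f$. Hence every knot with Alexander polynomial $\Delta$ is algebraically slice (see Levine \cite{Le}), and the polynomial of a ribbon disc for it can only be $f$ or $\bar f$.

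The three roots of $f$ are distinct and have product $1$, over $\C$ in the first case and in characteristic $5$ in the second. So in both cases Theorem~\ref{B} gives an algebraically slice knot whose $2$--loop polynomial proves that it is not ribbon.
\end{example}

\subsection{The range of the $2$--loop polynomial}
To state a converse of Theorem~\ref{A}, we need an identity which holds for all knots.

\begin{Theorem}\label{C}
\begin{enumerate}
\item For every knot $K$ and every root $\alpha\in\F$ of its Alexander polynomial $\Delta$, the element $P=\Theta_K$ satisfies
\begin{equation}\label{rel}
2P(\alpha,\alpha,\alpha^{-2})+\Delta(\alpha^2)\,P(\alpha,\alpha^{-1},1)=0.
\end{equation}
\item Let $\Delta$ be an Alexander polynomial such that $\Delta(t)\Delta(t^2)$ has no repeated complex root. The $2$--loop polynomials of the knots with Alexander polynomial $\Delta$ span, over $\Q$, the space $\mathcal S_\Delta$ of all $P\in(R\otimes\Q)^\Gamma$ which vanish at $(1,1,1)$ and satisfy \eqref{rel} for every complex root $\alpha$ of $\Delta$.
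\item Suppose moreover that $\Delta=f\bar f$ with $f\in\Lambda$. The $2$--loop polynomials of the knots which bound a ribbon disc with polynomial $f$ span the space of all $P\in\mathcal S_\Delta$ which vanish at each complex point whose coordinates are roots of $f$.
\end{enumerate}
\end{Theorem}

\subsection{Cup products}
Let $M$ be the result of $0$--surgery on $K$, and let $\xi$ generate $H^1(M;\Z)$. Let $\F_\alpha$ be the local system on $M$ with fibre $\F$ on which a meridian acts by $\alpha$. For three classes of degree one whose local systems have trivial tensor product, set $\tau(x,y,z)=\langle x\cup y\cup z,[M]\rangle$. If $\alpha$ is a simple root of $\Delta$, then $H^1(M;\F_\alpha)$ is one-dimensional.

\begin{Theorem}\label{D}
Let $(\alpha,\beta,\gamma)$ be a point whose coordinates are simple roots of $\Delta$. Let $x,y,z$ generate the first cohomology of $M$ with coefficients in $\F_\alpha,\F_\beta,\F_\gamma$, and let $x',y',z'$ do the same for $\alpha^{-1},\beta^{-1},\gamma^{-1}$. Then
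\[
\frac{\Theta_K(\alpha,\beta,\gamma)}{\Delta'(\alpha)\Delta'(\beta)\Delta'(\gamma)}
=\pm\frac{\tau(x,y,z)\,\tau(x',y',z')}{\tau(\xi,x,x')\,\tau(\xi,y,y')\,\tau(\xi,z,z')}.
\]
\end{Theorem}

The proof also extends the last assertion of Theorem~\ref{A} to topologically homotopy ribbon knots (Corollary~\ref{hr}).

\subsection{Organization of the paper}
Section~\ref{s2} recalls the Kontsevich invariant of bottom tangles in a solid torus and introduces our local moves. In Section~\ref{s3} we derive a formula for $\Theta_K$ and prove Theorem~\ref{B} and Theorem~\ref{C}(1). Theorem~\ref{A} is proved in Section~\ref{s4}, the rest of Theorem~\ref{C} in Section~\ref{s5}, and Theorem~\ref{D} in Section~\ref{s6}. Section~\ref{s7} contains some remarks.

\begin{remark}
Our main external input is the surgery formula of Kricker and Garoufalidis--Kricker, stated as Theorem~\ref{kr}. The use of claspers to vary the loop expansion is due to Garoufalidis and Rozansky \cite{GR}, whose work covers the case $\Delta=1$ of Theorem~\ref{C}(2). It was developed further by March\'e \cite{Ma} and Moussard \cite{Mo}. Ohtsuki \cite{Oh} computed $\Theta_K$ from a Seifert surface and bounded its degree by the genus.

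Theorem~\ref{D} is a twisted analogue of Lescop's formula \cite{Les} for her invariant of $3$--manifolds with first Betti number $3$. Multilinear forms of knots were studied by Turaev \cite{Tu}, and Park and Powell \cite{PP} obtained a ribbon obstruction from triple linking numbers of curves on a Seifert surface. Thus the idea that triple products obstruct ribbon discs is not new. The point here is that the Kontsevich invariant detects such an obstruction.
\end{remark}

\section{Bottom tangles in a solid torus}\label{s2}

In this section we fix notation, state the facts about the Kontsevich invariant which we use, and construct local moves.

\subsection{Null bottom tangles}
Let $V$ be the product of a planar annulus with an interval. We regard $V$ as the exterior of an unknot $U\subset S^3$. A \emph{bottom tangle} in $V$ is a framed, oriented tangle $T=T_1\cup\dots\cup T_n$ of arcs whose endpoints lie in consecutive pairs on a fixed segment of $\partial V$. Joining the two ends of each arc gives its \emph{closure}, a framed link $L$. The trivial bottom tangle is denoted by $\eta_n$.

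We call $T$ \emph{null} if each $L_i$ is null-homotopic in $V$. In this case $T$ is obtained from $\eta_n$ by crossing changes and framing changes. A lift of the fixed segment to the universal cover of $V$ determines lifts $\tilde L_i$ of the $L_i$. The \emph{linking matrix} $W$ of $T$ is defined by
\[
W_{ij}=\sum_{a\in\Z}\lk(\tilde L_i,t^a\tilde L_j)\,t^a .
\]
It satisfies $W^*=W$, where $*$ denotes the conjugate transpose. We label the lift $t^a\tilde L_i$ by the \emph{monomial} $t^ae_i\in\Lambda^n$.

A null bottom tangle \emph{presents} a knot $K$ if surgery on its closure turns $(S^3,U)$ into $(S^3,K)$. Every knot has such a presentation, and $\det W=\pm\Delta$. For a presentation, and for $u,v\in\Lambda^n$, we set
\[
N=\Delta W^{-1},\qquad \ell(u,v)=u^{\mathsf T}W^{-1}\bar v .
\]
Thus $N$ is the adjugate of $W$ up to sign, and $\ell(v,u)=\overline{\ell(u,v)}$.

\subsection{The Kontsevich invariant}
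To define $Z(T)$, one cuts $V$ along a meridian disc, takes the combinatorial Kontsevich invariant for a rational even associator, and records the cut by a bead $t$ on each strand crossing it. See \cite{Kr,GK}, and Habiro--Massuyeau \cite{HM} for a functorial treatment. If $T$ is null, the beads can be moved off the strands. Then $Z(T)$ is a grouplike series of Jacobi diagrams on $n$ intervals with beads on the edges. The degree of a diagram is half its number of vertices. We use the normalization appropriate to surgery, which includes a power of the invariant $\nu$ of the unknot on each component.

Let $\chi$ be the Poincar\'e--Birkhoff--Witt isomorphism, and set
\[
z(T)=\log_\sqcup\chi^{-1}Z(T).
\]
This is a series of connected unitrivalent diagrams. On a tree, all the beads can be pushed to the legs. So the legs of a tree are labelled by elements of $\Lambda^n$, additively in each label and up to simultaneous multiplication by $t$. Trees with two, three and four legs are called \emph{struts}, \emph{tripods} and \emph{$H$--trees}. We denote the tripod part of $z(T)$ by $Y_T$.

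We use the following standard properties.
\begin{enumerate}
\item[(Z1)] The strut part of $z(T)$ is half the sum over $i$ of the struts with labels $e_i$ and $\sum_jW_{ij}e_j$.
\item[(Z2)] Deleting a component of $T$ deletes the diagrams with a leg on it. The series $z(\eta_n)$ contains no trees.
\item[(Z3)] On a tangle with $d$ double points, $Z$ equals the corresponding chord diagram plus terms of higher degree. A unit change of framing multiplies $Z$ by the exponential of $\pm\frac12$ times an isolated chord.
\item[(Z4)] Surgery on a strict tree clasper \cite{Hc} with $d+1$ disc-leaves changes $z(T)$ by $\pm D$ plus diagrams with at least $d$ trivalent vertices. Here $D$ is the underlying tree, and each leg is labelled by the signed sum of the lifts of $T$ which meet the lifted leaf. A half twist in an edge reverses the sign.
\item[(Z5)] Let $T^!$ be the mirror image of $T$, obtained by switching all crossings in a diagram on the annulus. In degree $d$ we have $Z(T^!)=(-1)^dZ(T)$.
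\item[(Z6)] The terms of $z(T)$ with at most two trivalent vertices can be written with coefficients in $\Z[\frac16]$.
\end{enumerate}
For (Z6), note that these terms have degree at most $3$. Up to this degree, the denominators in the values of a crossing, of the associator and of $\nu^{\pm1/2}$ involve only the primes $2$ and $3$. The same holds for the terms of $\chi^{-1}$ which create at most two vertices, since they come from the Campbell--Hausdorff series in length at most $3$.

\begin{theorem}[Kricker \cite{Kr}, Garoufalidis--Kricker \cite{GK}; see also \cite{Oh}]\label{kr}
Let $T$ present $K$. Remove the struts from $z(T)$ and take $\exp_\sqcup$ of the rest. Glue the legs in pairs in all possible ways, so that legs labelled $u$ and $v$ form an edge with bead $-\ell(u,v)$. The connected graphs with two vertices in the result give the $2$--loop part of $K$, up to a multiple of the theta graph without beads. The coefficient of this multiple lies in $\Z[\frac12]$ and depends only on the signature of $W(1)$.
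\end{theorem}

\subsection{Local moves}

\begin{lemma}\label{move}
Let $T$ be a null bottom tangle, and let $D$ be a tree with $d+1$ legs. Suppose that one leg is labelled $(1-t)t^ae_i$ and the others are labelled by monomials. For either sign, there is a null bottom tangle $T'$ such that
\begin{enumerate}
\item $z(T')=z(T)\pm D+(\text{diagrams with at least $d$ trivalent vertices})$,
\item the closures of $T$ and $T'$ are isotopic as framed links in $S^3$,
\item $T$ and $T'$ become isotopic in $V$ when their $i$th components are deleted.
\end{enumerate}
\end{lemma}

\begin{proof}
Push a finger of $T_i$ along a thin loop which runs to $U$, circles it once, and comes back. One side of the finger is then a lasso. It spans a thin disc $E\subset S^3$ which meets $U$ once and misses the rest of $T$.

Let the first leaf of a clasper be a small disc meeting the two strands in the neck of the lasso. These strands have opposite orientations and their lifts differ by $t$, so the label of the leaf is $1-t$ times a monomial, up to sign. Choose the other leaves and the edges away from $E$, with the winding numbers prescribed by $D$. Let $T'$ be the result of surgery. Then (1) follows from (Z4).

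In $S^3$ the lasso can be retracted across $E$, after which the first leaf misses the tangle. The leaf also misses the tangle once $T_i$ is deleted. Surgery on a tree clasper with such a leaf has no effect \cite{Hc}. This proves (2) and (3).
\end{proof}

We say that this move is \emph{based} on the $i$th component. If $d\ge2$, it does not change $W$.

\begin{example}\label{ex}
Start with $\eta_1$ with framing $+1$. The moves with $d=1$ change $W$ by $\pm(p+\bar p)$, where $p=(1-t)t^a$. These elements generate the group of symmetric Laurent polynomials vanishing at $1$. Hence, for every Alexander polynomial $\Delta$, some knot in $S^3$ has a presentation with $W=(\Delta)$.
\end{example}

\section{Values of the $2$--loop polynomial}\label{s3}

In this section we fix a null bottom tangle $T$ presenting a knot $K$.

\subsection{A formula for $\Theta_K$}
For rational functions $p,q$, set
\[
\{p,q\}=\Sym(p_1q_2),\qquad [p,q]=\{p,q\}-\{p,\bar q\}.
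\]
A connected trivalent graph with two vertices is a theta graph or a dumbbell. Consider a dumbbell with beads $p,q$ on its loops and $r$ on its bridge. The bead on a separating edge may be replaced by its value at $1$. The IHX relation at the bridge then turns the dumbbell into two theta graphs, whose symmetrization is $\pm r(1)[p,q]$.

Take an $H$--tree with labels $u_1,u_2$ at one vertex and $u_3,u_4$ at the other, and write $\ell_{ab}=\ell(u_a,u_b)$. Up to an overall sign, the three gluings of its legs give
\begin{equation}\label{H}
H(u_1,u_2,u_3,u_4)=\{\ell_{13},\ell_{24}\}-\{\ell_{14},\ell_{23}\}+[\ell_{12},\ell_{34}].
\end{equation}
The sign of the second term is forced by the AS relation. The sign of the third is forced by the IHX relation, which says that the sum of \eqref{H} over the cyclic permutations of $u_1,u_2,u_3$ is zero.

Similarly, the gluings of two tripods with labels $(u_1,u_2,u_3)$ and $(v_1,v_2,v_3)$ give
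\begin{equation}\label{Xi}
\begin{split}
\Xi={}&\Sym\sum_{\sigma\in S_3}\sgn(\sigma)\prod_{a=1}^3\ell(u_a,v_{\sigma(a)})(t_a)\\
&+\sum_{a,b\in\Z/3}\ell(u_a,v_b)(1)\,\bigl[\ell(u_{a+1},u_{a+2}),\ell(v_{b+1},v_{b+2})\bigr].
\end{split}
\end{equation}
The relative sign is the one in \eqref{H}, as one sees by gluing $u_a$ to $v_b$ first. We extend $H$ linearly and $\Xi$ bilinearly.

To the tripod with labels $(u_1,u_2,u_3)$ we associate the tensor
\[
\sum_{\pi\in S_3}\sgn(\pi)\,u_{\pi(1)}(t_1)\otimes u_{\pi(2)}(t_2)\otimes u_{\pi(3)}(t_3).
\]
It is well defined because $t_1t_2t_3=1$. Let $(Y_{ijk})$ be the tensor associated to $Y_T$. By (Z6), its entries lie in $R$.

\begin{proposition}\label{formula}
Let $H_T$ be the $H$--tree part of $z(T)$. Then
\begin{equation}\label{full}
\Theta_K=\Delta_1\Delta_2\Delta_3\bigl(\pm\tfrac12\Xi(Y_T,Y_T)\pm H(H_T)\bigr)+\rho,
\end{equation}
where $\rho$ lies in the ideal $(\Delta_1\Delta_2,\Delta_1\Delta_3,\Delta_2\Delta_3)$ of $R$. Modulo $I_\Delta$, we have
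\begin{equation}\label{lead}
\Theta_K\equiv\pm\sum Y_{ijk}\,N_{ii'}(t_1)\,N_{jj'}(t_2)\,N_{kk'}(t_3)\,\overline{Y_{i'j'k'}}.
\end{equation}
\end{proposition}

\begin{proof}
In Theorem~\ref{kr}, a graph with two vertices arises from two tripods, or from an $H$--tree, or from components of which one contains a cycle. In the last case the graph is a theta graph with at least two polynomial beads, or a dumbbell with a polynomial bead on a loop. By (Z6), its contribution lies in the stated ideal. So does that of the theta graph without beads. This proves \eqref{full}.

For $p,q\in\Delta^{-1}\Lambda$ we have $\Delta_1\Delta_2\Delta_3\{p,q\}\in I_\Delta$. So modulo $I_\Delta$ only the first line of \eqref{Xi} remains. Summing over the permutations of $t_1,t_2,t_3$ gives the contraction in \eqref{lead}. Since $N^*=N$, this contraction is fixed by the bar, which therefore contributes a factor $2$.
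\end{proof}

\subsection{Values at roots}
Let $\lambda\in\F$ be a root of $\Delta$. If $\ker W(\lambda)$ has dimension at least $2$, then $N(\lambda)=0$. Otherwise let $x_\lambda$ span the kernel. Since $W(\lambda)^{\mathsf T}=W(\lambda^{-1})$, we have
\begin{equation}\label{rank}
N(\lambda)=c_\lambda\,x_\lambda\,x_{1/\lambda}^{\mathsf T},\qquad c_\lambda\ne0.
\end{equation}

For $x\in\ker W(\lambda)$ and a label $u$, we write $x(u)=u(\lambda)^{\mathsf T}x$. For a point $(\alpha,\beta,\gamma)$ and vectors $x,y,z$ in the kernels of $W(\alpha),W(\beta),W(\gamma)$, set
\[
Y_T(x,y,z)=\sum Y_{ijk}(\alpha,\beta,\gamma)\,x_iy_jz_k .
\]
A single tripod contributes the determinant of the values of $x,y,z$ on its three labels. From \eqref{lead} and \eqref{rank} we obtain the following.

\begin{corollary}\label{triple}
Let $(\alpha,\beta,\gamma)$ be a point whose coordinates are roots of $\Delta$. If one of the three kernels has dimension at least $2$, then $\Theta_K(\alpha,\beta,\gamma)=0$. Otherwise
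\[
\Theta_K(\alpha,\beta,\gamma)=\pm c_\alpha c_\beta c_\gamma\,Y_T(x_\alpha,x_\beta,x_\gamma)\,Y_T(x_{1/\alpha},x_{1/\beta},x_{1/\gamma}).
\]
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{B}]
Take $T$ as in Example~\ref{ex}. Then $N=(1)$, and we can take $x_\lambda=1$ for every root $\lambda$. The tripod with labels $((1-t)te_1,e_1,te_1)$ takes the value
\[
\delta=\pm(\alpha-\beta)(\beta-\gamma)(\gamma-\alpha)\neq0
\]
at $(\alpha,\beta,\gamma)$, and likewise a value $\delta'\ne0$ at the inverse point. Add this tripod $j$ times by Lemma~\ref{move}. The resulting knot lies in $S^3$ and has Alexander polynomial $\Delta$. The value of its $2$--loop polynomial is $\pm(a+j\delta)(a'+j\delta')$, with $a,a'$ independent of $j$. This is nonzero for one of $j=0,1,2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}(1)]
Set $\mathbf p=(\alpha,\alpha,\alpha^{-2})$ and $\mathbf q=(\alpha,\alpha^{-1},1)$. The term $\rho$ in \eqref{full} vanishes at both points. If $N(\alpha)=0$, so do all the other terms. Otherwise, by \eqref{rank}, there are linear functions $x,x'$ of the labels such that $\Delta\,\ell(u,v)$ takes the value $x(u)x'(v)$ at $\alpha$ and $x'(u)x(v)$ at $\alpha^{-1}$.

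Consider \eqref{H}, and set $\omega_{ab}=x(u_a)x'(u_b)-x'(u_a)x(u_b)$. In $\Delta_1\Delta_2\Delta_3\{p,q\}$, only the four summands of $\Sym$ which involve just $t_1$ and $t_2$ contribute at $\mathbf p$ and $\mathbf q$. Substituting, we find the following values.
\[
\begin{array}{l|cc}
 & \mathbf p & \mathbf q\\ \hline
\Delta_1\Delta_2\Delta_3\bigl(\{\ell_{13},\ell_{24}\}-\{\ell_{14},\ell_{23}\}\bigr) & 0 & -2\omega_{12}\omega_{34}\\
\Delta_1\Delta_2\Delta_3\,[\ell_{12},\ell_{34}] & 2\Delta(\alpha^2)\omega_{12}\omega_{34} & -2\omega_{12}\omega_{34}
\end{array}
\]
Hence $\Delta_1\Delta_2\Delta_3H$ satisfies \eqref{rel}.

Now multiply \eqref{Xi} by $\Delta_1\Delta_2\Delta_3$. The first line vanishes at $\mathbf p$, because it is alternating in the labels and the same function $x$ occurs in two slots. At $\mathbf q$, expand the first line according to the pair $(u_a,v_b)$ which is evaluated at $t_3=1$. It follows that, after multiplication by $\Delta_1\Delta_2\Delta_3$, $\Xi$ takes the same values at $\mathbf p$ and $\mathbf q$ as
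\[
\sum_{a,b\in\Z/3}\ell(u_a,v_b)(1)\,H(u_{a+1},u_{a+2},v_{b+1},v_{b+2}).
\]
So every term in \eqref{full} satisfies \eqref{rel}.
\end{proof}

\begin{example}
The $2$--loop polynomial of the trefoil is proportional to $P=\sum_{i\ne j}t_it_j^{-1}-\sum_i(t_i^2+t_i^{-2})$. For $\alpha=e^{\pi i/3}$ we have $P(\mathbf p)=P(\mathbf q)=1$ and $\Delta(\alpha^2)=-2$, as \eqref{rel} requires.
\end{example}

\section{Ribbon knots}\label{s4}

In this section we describe ribbon knots by bottom tangles and prove Theorem~\ref{A}.

\subsection{Ribbon presentations}

\begin{definition}
A \emph{ribbon presentation} is a null bottom tangle with components $A_1,\dots,A_m,B_1,\dots,B_m$ such that
\begin{enumerate}
\item[(R1)] deleting $B_1,\dots,B_m$ leaves $\eta_m$,
\item[(R2)] in $S^3$, the closure is a split union of $0$--framed Hopf links $A_i\cup B_i$.
\end{enumerate}
\end{definition}

By (R2), a ribbon presentation presents a knot in $S^3$. By (R1), we have
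\begin{equation}\label{block}
W=\begin{pmatrix}0&F\\F^*&Q\end{pmatrix},\qquad
W^{-1}=\begin{pmatrix}-F^{*-1}QF^{-1}&F^{*-1}\\F^{-1}&0\end{pmatrix}
\end{equation}
for some $m\times m$ matrices $F$ and $Q$. The following is a form of the usual handle description of a ribbon disc \cite[Section 6.2]{GS}.

\begin{proposition}\label{rib}
A knot bounds a ribbon disc with polynomial $f$ or $\bar f$ if and only if it has a ribbon presentation in which $\det F$ is $f$ or $\bar f$, up to a unit.
\end{proposition}

\begin{proof}
Suppose that a ribbon presentation is given. By (R2), the $B_i$ bound disjoint discs $D_i$, each meeting the rest of the link in one point, which lies on $A_i$. Slide each strand of $U$ which meets $D_i$ over $A_i$. The Hopf links can then be erased. The resulting knot is a fusion of $U$ with parallel copies of the $A_i$. These curves form an unlink by (R1), so the knot is ribbon.

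Conversely, suppose that $K$ is obtained from an unlink $O_0\cup\dots\cup O_m$ by bands $b_i$ joining $O_0$ to $O_i$. Set $A_i=O_i$ for $i\ge1$. Let $B_i$ be the boundary of a thin disc which follows the core of $b_i$, twists with $b_i$, and is pierced once by $O_0$ and once by $O_i$. Give all these curves framing $0$. Then (R2) holds, and the slides just described turn $O_0$ into $K$.

We have $\lk(O_0,B_i)=\pm1$ and $\lk(A_j,B_i)=\pm\delta_{ij}$. Slide $O_0$ once over each $A_i$, along a band missing the interiors of the spanning discs of the unlink, and choose the orientations so that the linking numbers with the $B_i$ become zero. The result $U$ still gives $K$ after surgery, and $U\cup A_1\cup\dots\cup A_m$ is an unlink. Move the $A_i$ into standard position in the exterior $V$ of $U$, and join the $B_i$ to $\partial V$ by arcs. This gives a ribbon presentation.

In both directions, the exterior of the ribbon disc has a handle decomposition with dotted circles $U,A_1,\dots,A_m$ and $2$--handles $B_1,\dots,B_m$. Its Alexander module is therefore presented by $F^*$.
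\end{proof}

\subsection{Proof of Theorem~\ref{A}}
The assertion is symmetric in $f$ and $\bar f$, so we may take a ribbon presentation with $\det F=f$. Call an index a \emph{$B$--index} if it belongs to one of $B_1,\dots,B_m$. By \eqref{block}, the entry $N_{ii'}$ is divisible by $\bar f$ if $i$ is a $B$--index, is divisible by $f$ if $i'$ is a $B$--index, and is zero if both are.

By (R1) and (Z2), $Y_{ijk}=0$ unless one of $i,j,k$ is a $B$--index. Consider a nonzero term in \eqref{lead}. One of its three factors $N$ has a $B$--index as row index, and so is divisible by some $\bar f(t_a)$. One of them has a $B$--index as column index, and so is divisible by some $f(t_b)$. These are different factors, since the term is nonzero. Hence the term lies in $I_fI_{\bar f}$.

Finally, $I_\Delta\subset I_fI_{\bar f}$ because $\Delta=f\bar f$. The theorem now follows from Proposition~\ref{formula}.\qed

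\section{The range of the $2$--loop polynomial}\label{s5}

In this section we prove parts (2) and (3) of Theorem~\ref{C}, which we call the \emph{general case} and the \emph{ribbon case}. All the spaces involved are defined over $\Q$, so we may work over $\C$. Let $\mathcal V$ be the span of the $2$--loop polynomials in question, and let $\mathcal S$ be the space claimed to equal it. By Theorem~\ref{C}(1) and Theorem~\ref{A}, we have $\mathcal V\subset\mathcal S$.

\subsection{Admissible moves}
In the general case, start with the tangle of Example~\ref{ex}. In the ribbon case, normalize $f$ by $f(1)=1$, and start with a Hopf tangle $A\cup B$ in a ball. Apply Lemma~\ref{move} with struts which are based on $B$ and have their other leg on $A$. This gives a ribbon presentation with linking matrix
$\left(\begin{smallmatrix}0&f\\\bar f&0\end{smallmatrix}\right)$.
In both cases add one more Hopf tangle $A'\cup B'$ in a ball, and call the result $T^0$.

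We now allow labels with complex coefficients. Call a label \emph{admissible} if it is divisible by $1-t$ and, in the ribbon case, is supported on $B$ and $B'$.

Consider the moves of Lemma~\ref{move} with $d\ge2$ whose distinguished label is admissible. They preserve $W$ and the closure in $S^3$. In the ribbon case they also preserve (R1). So they produce knots in the class under consideration. (Reversing the orientation of a knot exchanges $f$ and $\bar f$ and preserves $\Theta_K$.)

By Theorem~\ref{kr}, a move with $d=3$ changes $\Theta_K$ by $\pm\Delta_1\Delta_2\Delta_3H(D)$. By linearity, we obtain
\begin{equation}\label{inV}
\Delta_1\Delta_2\Delta_3\,H(u_1,u_2,u_3,u_4)\in\mathcal V\quad\text{if some $u_a$ is admissible.}
\end{equation}

For a root $\lambda$ of $\Delta$, the kernel of $W(\lambda)$ is spanned by a basis vector $x_\lambda$. In the general case it is $e_1$. In the ribbon case it is $e_B$ if $f(\lambda)=0$, and $e_A$ otherwise. Set
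\[
u_\lambda=\frac{(1-t)\Delta(t)}{t-\lambda}\,x_\lambda .
\]
Then $x_\mu(u_\lambda)\ne0$ if and only if $\mu=\lambda$. By \eqref{rank}, $\ell(u_\lambda,u_\mu)$ is a Laurent polynomial unless $\mu=\lambda^{-1}$, in which case its only pole in $\C^\times$ is at $\lambda$. At least one of $u_\lambda$ and $u_{1/\lambda}$ is admissible.

\subsection{Reduction to finitely many points}
Call a point \emph{double} or \emph{triple} if exactly two or three of its coordinates are roots of $\Delta$. Since $\Delta(\alpha^2)\neq0$ for each root $\alpha$, the points in the $\Gamma$--orbits of $(\alpha,\alpha,\alpha^{-2})$ and $(\alpha,\alpha^{-1},1)$ are double. We call them \emph{special}. Any other double or triple point has distinct coordinates, none equal to $1$. Its stabilizer in $\Gamma$ is therefore trivial.

\begin{lemma}\label{ideal}
If $P\in(R\otimes\C)^\Gamma$ vanishes at $(1,1,1)$ and at the double points, and vanishes to second order at the triple points, then $P\in\mathcal V$.
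\end{lemma}

\begin{proof}
In \eqref{inV}, take $u_1=(1-t)p\,e_{B'}$ with $p\in\C[t^{\pm1}]$, take $u_3=e_{A'}$, and take $u_2,u_4$ supported on the other components. Then $H=\pm\{(1-t)p,\ell_{24}\}$. The possible $\ell_{24}$ span $\Delta^{-1}\C[t^{\pm1}]$. In the ribbon case this uses that $f$ and $\bar f$ are coprime. Hence $\mathcal V$ contains $\Sym((1-t_1)\Delta_1\Delta_3\,r)$ for all $r\in R\otimes\C$. By averaging, it contains every invariant element of the ideal
\[
J=\bigl((1-t_i)\Delta_i\Delta_k\ :\ i\ne k\bigr).
\]
The zeros of $J$ are $(1,1,1)$, the double points and the triple points. Since the roots of $\Delta$ are simple, $J$ is locally the maximal ideal at the first two kinds of zeros. At a triple point, $\Delta_1,\Delta_2,\Delta_3$ have pairwise independent differentials, so $J$ is locally the square of the maximal ideal. Thus $P\in J$.
\end{proof}

\subsection{Proof of Theorem~\ref{C}(2) and (3)}
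Let $P\in\mathcal S$. We subtract elements of $\mathcal V$ from $P$ until Lemma~\ref{ideal} applies. The difference stays in $\mathcal S$, so it always vanishes at $(1,1,1)$.

\textbf{Step 1}\quad\emph{Values at triple points.}
By moves with $d=2$, we can add to $Y_{T^0}$ any integral combination of the tripods allowed in Lemma~\ref{move} with admissible distinguished label. Let $D,D'$ be two such combinations. Take the alternating sum of the $2$--loop polynomials of four knots, obtained by adding $0$, $D$, $D'$ and $D+D'$. By Corollary~\ref{triple}, its value at each triple point $\mathbf p=(\alpha,\beta,\gamma)$ is
\begin{equation}\label{polar}
\pm c_\alpha c_\beta c_\gamma\bigl(D(\mathbf p)D'(\mathbf p^{-1})+D'(\mathbf p)D(\mathbf p^{-1})\bigr),
\end{equation}
where $D(\mathbf p)$ is the value of $D$ on $(x_\alpha,x_\beta,x_\gamma)$. By bilinearity, $\mathcal V$ contains an element with the values \eqref{polar} for any two tripods $D,D'$ which each have an admissible label.

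Fix $\mathbf p$. In the ribbon case, $P$ already vanishes at $\mathbf p$ if its coordinates are all roots of $f$ or all roots of $\bar f$. In every other situation, the tripods with labels $(u_\alpha,u_\beta,u_\gamma)$ and $(u_{1/\alpha},u_{1/\beta},u_{1/\gamma})$ each have an admissible label. For these tripods, \eqref{polar} is nonzero exactly on the orbit of $\mathbf p$. So we may assume that $P$ vanishes at all triple points.

\textbf{Step 2}\quad\emph{Derivatives at triple points, and non-special double points.}
Let $\alpha,\beta$ be roots with $\beta\ne\alpha^{\pm1}$, and set $\mathbf p=(\alpha,\beta,(\alpha\beta)^{-1})$. Apply \eqref{inV} to $(u_\alpha,u_\beta,u_{1/\alpha},u_{1/\beta})$. In \eqref{H}, the only beads with poles are $\ell_{13}$, at $\alpha$, and $\ell_{24}$, at $\beta$.

Hence, outside the orbit of $\mathbf p$, this element of $\mathcal V$ vanishes at all double points and vanishes to second order at all triple points. If $\mathbf p$ is double, the value at $\mathbf p$ is nonzero. If $\mathbf p$ is triple, the element is a nonzero multiple of $\Delta_3$ to first order at $\mathbf p$. Using the other pairs of coordinates of $\mathbf p$, we also obtain $\Delta_1$ and $\Delta_2$. So we may assume that $P$ vanishes at the non-special double points, and to second order at the triple points.

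\textbf{Step 3}\quad\emph{Special points.}
Apply \eqref{inV} to $(u_\alpha,u_{1/\alpha},u_\alpha,u_{1/\alpha})$. All the poles of the beads are at $\alpha^{\pm1}$. So this element vanishes to second order at the triple points, and vanishes at the double points outside the two special orbits belonging to $\alpha$. By the table in Section~\ref{s3}, its value at $(\alpha,\alpha,\alpha^{-2})$ is $2\Delta(\alpha^2)\omega_{12}\omega_{34}\ne0$.

So we may assume that $P(\alpha,\alpha,\alpha^{-2})=0$ for every root $\alpha$. Then \eqref{rel} gives $P(\alpha,\alpha^{-1},1)=0$, and Lemma~\ref{ideal} completes the proof.\qed

\section{Triple cup products}\label{s6}

In this section we identify $Y_T(x,y,z)$ with a cup product and prove Theorem~\ref{D}.

\subsection{Cup products and operations on links}
Let $L\subset V$ be a framed, oriented link with null-homotopic components and chosen lifts. We do not assume that it presents a knot. Let $X_L$ be obtained from $S^1\times B^3$ by attaching $2$--handles along $L$, and set $M_L=\partial X_L$. If $L$ presents $K$, then $M_L=M$.

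For $\lambda\ne1$, the circle is acyclic with coefficients in $\F_\lambda$. So the pair $(X_L,M_L)$ gives an exact sequence
\begin{equation}\label{seq}
0\to H^1(M_L;\F_\lambda)\to\F^n\xrightarrow{\,W(\lambda)\,}\F^n\to H^2(M_L;\F_\lambda)\to0,
\end{equation}
in which the first map is evaluation on meridians. Fix a point $(\alpha,\beta,\gamma)$ with no coordinate equal to $1$. For vectors $x,y,z$ in the kernels of $W(\alpha),W(\beta),W(\gamma)$, let $\tau_L(x,y,z)$ be the triple cup product of the corresponding classes.

\begin{lemma}\label{cup}
\begin{enumerate}
\item Suppose that two distinct components have lifts on which each of $x,y,z$ takes equal values. Then the oriented band sum of these components, along a band joining these lifts, does not change $\tau$.
\item If $L$ and $L'$ lie in disjoint parallel copies of $V$, or if $L'$ lies in a ball disjoint from $L$, then $\tau_{L\cup L'}=\tau_L+\tau_{L'}$.
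\item For the mirror image we have $\tau_{L^!}=\tau_L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Slide the first component over the second along the band. This does not change the $3$--manifold, and the three classes vanish on the new meridian of the second component. They therefore extend over the $2$--handle cobordism which deletes that component. The triple product is invariant under such a cobordism.

(2) In the first case, the two copies of $V$ are separated by a torus which is acyclic for the three local systems. So each class is a sum of classes supported on the two sides, and the mixed products vanish. In the second case the manifold is a connected sum, and the same conclusion holds.

(3) The reflection reverses the orientation of the manifold and of each meridian. The four signs cancel.
\end{proof}

\begin{proposition}\label{Ytau}
There is a universal sign $\varepsilon$ such that $Y_T(x,y,z)=\varepsilon\,\tau_L(x,y,z)$ for every null bottom tangle $T$ with closure $L$.
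\end{proposition}

\begin{proof}
We use a product like that of \cite[Section 13]{Ha}. For null bottom tangles $T,T'$ with $n$ components, define $T*T'$ by placing them in two layers of $V$ and joining the end of $T_i$ to the beginning of $T'_i$. We compute both sides of the proposition for $T*T^!$.

Set $Z^0(T)=Z(T)Z(\eta_n)^{-1}$. We claim that
\[
Z^0(T*T')\equiv Z^0(T)Z^0(T')\quad\text{modulo degree $3$.}
\]
This is clear if $T$ or $T'$ is trivial. By (Z3), the two sides have the same second difference when one crossing or framing change is made in $T$ and one in $T'$. The claim follows by telescoping.

By (Z5), the part of $Z^0(T*T^!)$ of degree $2$ is $2Z^0_2(T)-Z^0_1(T)^2$, where subscripts denote degrees. The square has no tripod part under $\chi^{-1}$. Indeed, a tripod arises by bracketing an end of one chord with an end of another, and the two orders of the chords give opposite signs. Thus $Y_{T*T^!}=2Y_T$.

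The closure of $T*T^!$ is a band sum of $L$ and $L^!$. By Lemma~\ref{cup}, its triple product on $(x,y,z)$ is $2\tau_L(x,y,z)$. As $2$ is invertible, it suffices to prove the proposition for $T*T^!$.

Express $T$ by framing changes and claspers of degree one on $\eta_n$. Then $T^!$ is given by the opposite framing changes and by homotopic claspers of the opposite signs. Modulo $C_2$--moves, we may slide leaves past those of other claspers, change the edges by homotopy, and cancel parallel claspers of opposite signs \cite[Section 4]{Hc}. Hence $T*T^!$ is obtained from $\eta_n$ by $C_2$--moves. All the tangles in this sequence have $W=0$, and both sides of the proposition vanish for $\eta_n$.

A $C_2$--move is a band sum with $0$--framed Borromean rings in a ball, along bands leading to three lifts $u_1,u_2,u_3$. By (Z4), it changes $Y(x,y,z)$ by the determinant of the values of $x,y,z$ on $u_1,u_2,u_3$, up to a universal sign. By Lemma~\ref{cup}, it changes $\tau$ by the triple product of the $3$--torus on these values. This is the same determinant, up to a universal sign.
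\end{proof}

\subsection{Proof of Theorem~\ref{D}}
Let $T$ present $K$, and take $x=x_\alpha$ and $x'=x_{1/\alpha}$ in \eqref{rank}. Differentiate the identity $NW=\Delta\cdot\mathrm{id}$ at $\alpha$ and apply it to $x$. This gives
\[
c_\alpha\,x'^{\mathsf T}W'(\alpha)\,x=\Delta'(\alpha),
\]
where $W'$ is the derivative of $W$.

The Bockstein homomorphism for the coefficients $\F[t^{\pm1}]/(t-\alpha)^2$ is $\pm\alpha^{-1}\xi\cup(-)$. In terms of \eqref{seq}, it sends $x$ to the class of $\pm W'(\alpha)x$. The Poincar\'e pairing of this class with $x'$ is induced by the standard pairing on $\F^n$. Hence
\[
\tau(\xi,x,x')=\pm\alpha\,x'^{\mathsf T}W'(\alpha)\,x,\qquad
c_\alpha=\pm\frac{\alpha\,\Delta'(\alpha)}{\tau(\xi,x,x')}.
\]
The same holds for $\beta$ and $\gamma$. Since $\alpha\beta\gamma=1$, the theorem follows from Corollary~\ref{triple} and Proposition~\ref{Ytau}.\qed

\begin{corollary}\label{hr}
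Suppose that $K$ bounds a locally flat disc in $B^4$ with exterior $X$ such that $\pi_1M\to\pi_1X$ is surjective. Let $f$ be the order of $H_1(X;\Lambda)$. Then $\Theta_K$ vanishes at each point whose coordinates are roots of $f$.
\end{corollary}

\begin{proof}
A root $\lambda$ of $f$ is different from $1$. The group
\[
H^1(X;\F_\lambda)=\operatorname{Hom}_\Lambda(H_1(X;\Lambda),\F_\lambda)
\]
is nonzero, and it injects into $H^1(M;\F_\lambda)=\ker W(\lambda)$. By Corollary~\ref{triple}, we may assume that the three kernels are one-dimensional. Their generators then extend over $X$, so their triple product on $M=\partial X$ is zero. Now apply Proposition~\ref{Ytau} and Corollary~\ref{triple}.
\end{proof}

\section{Remarks}\label{s7}

\subsection{Slice knots}
We do not know whether the conclusion of Theorem~\ref{A} holds, for some $f$, for all slice knots. The proof of Corollary~\ref{hr} needs classes on $M$ which extend over $X$, and it obtains them from the surjectivity of $\pi_1M\to\pi_1X$. A smoothly slice knot with Alexander polynomial $(t^3-t-1)(t^{-3}-t^{-1}-1)$ whose $2$--loop polynomial is nonzero at the three roots of $t^3-t-1$ would be a counterexample to the slice--ribbon conjecture.

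\subsection{The invariant $\theta$}
Our results concern the $2$--loop polynomial of the Kontsevich invariant. They apply to the invariant $\theta$ of \cite{BV} once the two are identified, and we have not used or proved this identification.

\subsection{Integral ranges}
Theorem~\ref{C} describes rational spans. It does not describe the sets of values themselves, or the spans when $\Delta(t)\Delta(t^2)$ has repeated roots. The integral range is subject to further conditions. For $f=3t^3-4t+2$, taking norms shows that no product of three complex roots of $f$ equals $1$. So $I_f$ generates the unit ideal of $R\otimes\Q$, and yet Theorem~\ref{A} gives an obstruction modulo $5$.

\end{document}
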